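\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ft}{F^{(2)}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\supp}{supp}

\title[Counting closed geodesics in arbitrary rank]{Counting closed geodesics in compact locally CAT(0) spaces of arbitrary rank}
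\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ act geometrically on a proper CAT(0) space $X$ of entropy $h>0$ and rank $r$. Suppose $X$ is a cube complex, a Hadamard manifold, an irreducible geodesically complete space, or any product whose factors satisfy rank rigidity. Weight each parallel class of closed geodesics in $\G\backslash X$ by the volume of the compact $r$-dimensional flat that it sweeps out. We prove that the classes of length $\le t$ have total weight asymptotic to $(2\pi t/h)^{(r-1)/2}e^{ht}/h$, divided by the order of a holonomy group and, in arithmetic cases of higher rank, multiplied by an explicit periodic function. We also prove that these flats equidistribute, and we find exact asymptotics for orbit growth and for volumes of balls.
\end{abstract}

\maketitle

\section{Introduction}

Let a group $\G$ act geometrically (properly, cocompactly, and isometrically) on a proper $\CAT(0)$ space $X$. Write $P_t$ for the number of conjugacy classes of translation length at most $t$. For a free action, the nontrivial classes are the parallel classes of oriented closed geodesics in $\G\backslash X$. Write $N_t(x,y)$ for the number of $\g\in\G$ with $d(x,\g y)\le t$. The exponential growth rate $h$ of $N_t$ is the entropy.

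For closed manifolds of negative curvature, Margulis \cite{margulis} showed that $P_t\sim e^{ht}/ht$ and that $e^{-ht}N_t(x,y)$ converges. Roblin \cite{roblin} extended both statements to $\CAT(-1)$ spaces with non-arithmetic length spectrum. Building on his construction of the Bowen--Margulis measure \cite{ricks-mixing}, Ricks \cite{ricks} proved the first statement for free actions on geodesically complete $\CAT(0)$ spaces with a rank one axis, again in the non-arithmetic case. Link \cite{link} proved the second in the rank one setting.

Without a rank one axis, both statements fail. Knieper \cite{knieper} proved that balls in the universal cover of a non-flat closed manifold of nonpositive curvature and rank $r$ have volume comparable to $t^{(r-1)/2}e^{ht}$. The order of $P_t$ is not even determined by $h$ and $r$. It is $e^{ht}/t^{1/2}$ for the product of a hyperbolic surface with a circle, and $e^{ht}/t^{3/2}$ for a product of two hyperbolic surfaces.

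In a locally symmetric space, the remedy is to weight each closed geodesic by the volume of the flat torus that contains it. Prime geodesic theorems of this kind are due to Deitmar \cite{deitmar} and Dang and Li \cite{dang-li}, and for affine buildings to Deitmar and McCallum \cite{deitmar-mccallum}. The asymptotics of $N_t$ in symmetric spaces are in \cite{drs,em}. These results rest on harmonic analysis on a Lie group or a building. That tool is missing for an irreducible lattice in a product of singular rank one spaces, a case that cannot be avoided even among cube complexes. Conformal densities for such products were studied by Link \cite{link-products}.

We treat all these spaces together.

\begin{definition}\label{standard}
The action is \emph{standard} if $X$ has a closed, convex, $\G$-invariant subset
\[Y=E\times X_1\times\dots\times X_k,\qquad k\ge1,\]
such that $\G$ preserves the splitting up to permuting the $X_i$, the factor $E$ is a Euclidean space (possibly a point), and each $X_i$ is of one of three types.
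\begin{itemize}
\item[(R)] The stabilizer in $\G$ of the factor $X_i$ has no finite orbit in $\bd X_i$, and one of its elements has a rank one axis in $X_i$.
\item[(S)] $X_i$ is an irreducible symmetric space of noncompact type and rank $\ge2$.
\item[(B)] $X_i$ is a thick, irreducible, locally finite affine building of dimension $\ge2$.
\end{itemize}
The \emph{rank} $r$ is $\dim E$ plus the sum of the ranks of the $X_i$. A factor of type (R) has rank $1$, and the rank of a building is its dimension.
\end{definition}

The group $\G$ need not split, and it may have torsion. The known rank rigidity theorems \cite{ballmann,caprace-sageev,cls} give the following.

\begin{proposition}\label{examples}
Suppose $\G$ is not virtually abelian. The action is standard in each of the following cases:
\begin{enumerate}
\item some element of $\G$ has a rank one axis in $X$;
\item $X$ is a Hadamard manifold;
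\item $X$ is a cube complex and $\G$ acts by automorphisms;
\item $X$ is geodesically complete and irreducible, or more generally geodesically complete with every irreducible factor admitting some geometric action.
\end{enumerate}
\end{proposition}

Let $\ell(\g)$ be the translation length of $\g\in\G$ and $Z(\g)$ its centralizer. If $Z(\g)$ has a subgroup $A\cong\Z^r$ of finite index, then $A$ acts by translations on an $r$-flat $\Pi$, and we put
\[\vol(\g)=\vol(A\backslash\Pi)\big/[Z(\g):A].\]
For all other $\g$ we put $\vol(\g)=0$. Define
\[\Psi_t=\sum_{[\g]:\ 0<\ell(\g)\le t}\vol(\g),\qquad
M(t)=\Big(\frac{2\pi t}{h}\Big)^{q}\,\frac{e^{ht}}{h},\qquad q=\frac{r-1}{2},\]
where the sum runs over conjugacy classes.

Two more invariants enter. The \emph{holonomy group} $H\le O(r)$ records how $\G$ rotates $E$, permutes the factors, and acts on their Weyl chambers (Section \ref{vector section}). It is finite if $E$ is a point, but it can be infinite in general \cite{leary-minasyan}. The \emph{period} $p\ge0$ is defined in Section \ref{mixing section}. We will show that $p=0$ unless every $X_i$ is a building or has totally disconnected boundary. Put $\Theta\equiv1$ if $p=0$, and otherwise put
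\[\Theta(t)=\frac{hp}{q!}\sum_{l\in p\Z,\ l\le t}\big(h(t-l)\big)^q e^{-h(t-l)},\qquad q!=\int_0^\infty x^qe^{-x}\,dx.\]
This function is $p$-periodic and has mean $1$. If $r=1$ and $p>0$, then all translation lengths lie in $p\Z$. As in \cite{ricks}, we leave that case aside.

\begin{maintheorem}\label{main}
Let $\G$ have a standard action of rank $r$ on a proper $\CAT(0)$ space. If $r=1$, assume $p=0$. Then
\[\lim_{t\to\infty}\frac{\Psi_t}{\Theta(t)M(t)}=\frac1{|H|},\]
where the right side is $0$ if $H$ is infinite.
\end{maintheorem}

\begin{maintheorem}\label{orbit}
Under the same hypotheses, for all $x,y\in X$,
\[N_t(x,y)=\big(c(x,y,t)+o(1)\big)M(t),\]
where $c$ is positive, continuous, and $p$-periodic in $t$. If $p=0$, then $c(x,y,t)=c(x)c(y)$ for a continuous function $c$ on $X$.

Moreover, if $\mu\ne0$ is a $\G$-invariant Radon measure on $X$, then $\mu(B(x,t))/M(t)$ converges to a positive constant when $p=0$, and is asymptotic to a positive $p$-periodic function when $p>0$.
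\end{maintheorem}

When $H$ is finite, the periodic flats also equidistribute (Theorem \ref{equidistribution}). If $r=1$ and the action is free, a nonzero weight is the length of the underlying primitive geodesic, and Theorem \ref{main} reads $\Psi_t\sim e^{ht}/h$. This is the Chebyshev form of Ricks' formula. For irreducible lattices in semisimple Lie groups, Dang and Li \cite{dang-li} prove the count with an exponential error term; we obtain no error term.

Case (4) of Proposition \ref{examples} is the only place where we use the recent preprint of Cavallucci, Lytchak, and Stadler \cite{cls}. For a geodesically complete product with a factor that admits no geometric action, rank rigidity of that factor is a hypothesis of our theorems, except in cases (2) and (3). We do not prove it.

Our method descends from the passage from mixing to counting in \cite{margulis,roblin,ricks}, in the vector-valued form used in \cite{sambarino,dang-li}. A ball of radius $t$ has most of its orbit points within distance about $\sqrt t$ of the rays that point in one regular direction $u$. We therefore flow in the direction $u$ and average over a large ball in the $r-1$ transverse flat directions. The Hopf argument of Babillot \cite{babillot} and Coud\`ene \cite{coudene} applies to these averaged operators, even when $\G$ rotates $E$, and the only obstruction that survives the averaging is a single circle factor.

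Sections \ref{vector section}--\ref{measure section} set up a common framework for the three types of factor. Section \ref{mixing section} proves averaged mixing. We then count orbit points in slabs, orbit points in balls, and periodic flats. The last three sections discuss the period, Proposition \ref{examples}, and nonuniform lattices.

\section{Preliminaries}

We refer to \cite{ballmann,bh} for $\CAT(0)$ geometry. For a proper $\CAT(0)$ space $X$, let $\overline X=X\cup\bd X$ carry the cone topology. The Tits metric $d_T$ on $\bd X$ is a length metric, and it is lower semicontinuous for the cone topology. The Busemann cocycle
\[b_\eta(x,y)=\lim_{z\to\eta}\big[d(x,z)-d(y,z)\big]\]
is jointly continuous, and it is concave in $y$.

A line has \emph{rank one} if it bounds no flat half-plane. Two boundary points are joined by a rank one line exactly when their Tits distance exceeds $\pi$. Fix a point $o\in X$. The next two lemmas hold for arbitrary isometries.

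\begin{lemma}[{\cite[Lemmas III.3.1--III.3.3]{ballmann}}]\label{ballmann}
Let $\xi,\eta$ be the endpoints of a rank one line.
\begin{enumerate}
\item There are neighborhoods $U,U'$ of $\xi,\eta$ in $\overline X$ such that every point of $U$ is joined to every point of $U'$ by a geodesic. All these geodesics meet one bounded set, and those that are lines have rank one.
\item If $\g_n^{-1}o\to\xi$ and $\g_no\to\eta$, then $\g_n$ has a rank one axis for large $n$.
\item Suppose the line is an axis of $\g$, oriented toward $\eta$. Then each of $\xi,\eta$ is joined to every other boundary point by a rank one line, and $\g^n\to\eta$ locally uniformly on $\bd X\smallsetminus\{\xi\}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[$\pi$-convergence \cite{ps}]\label{pi}
Suppose $\g_n^{-1}o\to\xi$, $\g_no\to\eta$, and $\zeta_n\to\zeta$, where $\xi,\eta,\zeta_n,\zeta\in\bd X$. If $d_T(\zeta,\xi)\ge\theta$ with $0<\theta\le\pi$, then every accumulation point $\zeta'$ of $\g_n\zeta_n$ satisfies $d_T(\zeta',\eta)\le\pi-\theta$. In particular, $\g_n\zeta_n\to\eta$ if a line joins $\zeta$ to $\xi$.
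\end{lemma}

For a geometric action, every $\g\in\G$ attains its translation length on a nonempty closed convex set $\Min(\g)$. The centralizer $Z(\g)$ acts geometrically on this set \cite{ruane}.

STANDING HYPOTHESIS: Through Section \ref{period section}, the action of $\G$ on $X$ is geometric and standard, and $o\in Y$. Note that $\bd X=\bd Y$. We also write $o$ for the projections of $o$ to the factors.

\section{Vector Distances and Densities}\label{vector section}

\subsection{Vector distances}
To each factor $X_i$ we attach a Euclidean vector space $V_i$, a closed cone $V_i^+$, a \emph{vector distance} $\kappa\colon X_i\times X_i\to V_i^+$, a compact space $F_i$ with a symmetric relation of \emph{opposition}, and cocycles $\sigma_\eta\colon X_i\times X_i\to V_i$ for $\eta\in F_i$.

In type (R), take $V_i=\R$, $V_i^+=[0,\infty)$, $\kappa=d$, $F_i=\bd X_i$, and $\sigma_\eta=b_\eta$. Call $\xi,\eta$ opposite if a rank one line joins them. By Lemma \ref{ballmann} this is an open condition, and the union $P(\xi,\eta)$ of the lines from $\xi$ to $\eta$ is the product of $\R$ with a compact set.

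In types (S) and (B), let $V_i$ be the model flat, $V_i^+$ a Weyl chamber, $\kappa$ the usual chamber-valued distance, and $F_i$ the space of chambers at infinity. For a unit vector $v\in V_i^+$, write $\eta(v)\in\bd X_i$ for the point of type $v$ in the chamber $\eta$. We use the following standard facts; see \cite{kl,klp,parkinson}.
\begin{enumerate}
\item[(i)] We have $|\kappa|=d$, and $\kappa$ is $1$-Lipschitz in each variable. Also $\kappa(y,x)=\iota\kappa(x,y)$, where $\iota$ is the opposition involution, and $\angle_x(y,\eta(v))\ge\angle(\kappa(x,y),v)$.
\item[(ii)] The map $(\eta,v)\mapsto\eta(v)$ is continuous and onto. Its restriction to regular $v$ is a homeomorphism onto the open set of regular boundary points.
\item[(iii)] There is a cocycle $\sigma_\eta$ with $b_{\eta(v)}=\ip v{\sigma_\eta}$ for all $v$. It satisfies $\sigma_\eta(x,y)=\kappa(x,y)$ when $y$ lies on a ray from $x$ to a point of $\eta$.
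\item[(iv)] Opposition is an open condition. Opposite chambers $\xi,\eta$ bound a unique maximal flat $P(\xi,\eta)$, which depends continuously on $(\xi,\eta)$. It is the parallel set of every regular line from $\xi$ to $\eta$.
\end{enumerate}

Regard $E$ as a vector space, and on it put $\kappa(x,y)=\sigma(x,y)=y-x$ and $\iota=-1$. In type (R) put $\iota=1$. Let
\[V=E\oplus V_1\oplus\dots\oplus V_k,\qquad V^+=E\times V_1^+\times\dots\times V_k^+,\qquad F=F_1\times\dots\times F_k.\]
Thus $\dim V=r$. Working in each coordinate, we obtain $\kappa\colon Y\times Y\to V^+$ with $|\kappa|=d$, and $V$-valued cocycles $\sigma_\eta$ for $\eta\in F$. Let $\Ft$ be the open set of pairs that are opposite in every factor.

Isometries carry Weyl chambers to Weyl chambers. Hence there is a homomorphism $\rho\colon\G\to O(V)$ with
\[\kappa(\g x,\g y)=\rho(\g)\kappa(x,y).\]
The \emph{holonomy group} is $H=\rho(\G)$. It acts on $V_1\oplus\dots\oplus V_k$ through a finite group. Fix a normal subgroup $H_0\le H$ of finite index that acts trivially there, taking $H_0=1$ if $H$ is finite. Put $\G_0=\rho^{-1}(H_0)$. This group preserves every factor.

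\subsection{Densities}

\begin{lemma}\label{densities}
For each $i$ there are a vector $\psi_i$ in the interior of $V_i^+$, depending only on $X_i$ and fixed by $\iota$, and a $\G_0$-equivariant family $(\nu^i_x)_{x\in X_i}$ of finite measures of full support on $F_i$, with the following properties.
\begin{enumerate}
\item $\frac{d\nu^i_x}{d\nu^i_y}(\eta)=e^{-\ip{\psi_i}{\sigma_\eta(x,y)}}$.
\item For every $\eps>0$ and $v\in V_i$, the set $\{y\in X_i:|\kappa(o,y)-v|\le1\}$ can be covered by at most $C_\eps e^{\ip{\psi_i}v+\eps|v|}$ unit balls.
\item The points opposite to any given point of $F_i$ form a nonempty open set. In types (S) and (B) this set has full measure.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Type} (S). Take for $\psi_i$ the sum of the positive roots with multiplicity, and for $\nu^i_x$ the probability measure invariant under the stabilizer of $x$. Then (1) is the formula for the Poisson kernel, (2) follows from the volume element in polar coordinates, and (3) says that the big Bruhat cell is conull.

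\emph{Type} (B). The thickness of a panel depends only on its type, so the results of \cite[Sections 1 and 3]{parkinson} apply. The number of good vertices at vector distance $\lambda$ from a given one is comparable to $e^{\ip{\psi_i}\lambda}$, where $\psi_i=\sum_{\alpha>0}c_\alpha\alpha$. Here $\alpha$ runs over the reduced root system, and the $c_\alpha$ are positive and Weyl invariant. The harmonic measures of the good vertices satisfy (1), and we use (1) to define $\nu^i_x$ at the other points.

For (3), fix $\xi\in F_i$, a good vertex $x$, and a strongly dominant coweight $\lambda$. Choose $\eta$ according to $\nu^i_x$, and let $y_j$ be the vertex at vector distance $j\lambda$ in the sector from $x$ to $\eta$. Given $y_j$, the germ at $y_j$ of the sector toward $\eta$ is uniformly distributed among the chambers of the link opposite to the one facing $x$. This germ is determined by $y_{j+1}$. Two chambers of a thick spherical building have a common opposite. So at each step, with conditional probability bounded below, the germ is opposite to the germ toward $\xi$, and then $\eta$ is opposite to $\xi$.

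In both types (S) and (B), reflection in a simple root $\alpha$ changes $\psi_i$ by a negative multiple of $\alpha$, so $\psi_i$ is interior to $V_i^+$. The involution $\iota$ permutes the weighted positive roots, so it fixes $\psi_i$.

\emph{Type} (R). Let $L$ be the closure of the image of $\G_0$ in $\Isom X_i$. Push left Haar measure on $L$ forward to the orbit of $o$, and let $\psi_i$ be the exponential growth rate of the measures of balls. By cocompactness, $\psi_i$ is finite and equals the growth rate of the covering numbers of balls. This gives (2). Patterson's construction applied to this measure, as in \cite{burger-mozes}, gives an equivariant family satisfying (1).

Let $\zeta^\pm$ be the endpoints of a rank one axis of an element of $\G_0$. Every point of $F_i$ is opposite to one of them, which gives (3). The support of $\nu^i_o$ is closed and invariant, hence infinite, so it contains $\zeta^\pm$ by Lemma \ref{ballmann}(3). Given $\eta\in F_i$, choose $\g_n$ with $\g_no\to\eta$ and $\g_n^{-1}o$ convergent. By Lemma \ref{pi}, one of the sequences $\g_n\zeta^\pm$ tends to $\eta$. Thus the support is all of $F_i$. Finally, if $\psi_i=0$ then $\nu^i_o$ is invariant, hence concentrated on $\{\zeta^\pm\}$ by Lemma \ref{ballmann}(3). So $\psi_i>0$.
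\end{proof}

Put $\psi=(0,\psi_1,\dots,\psi_k)\in V$, and define
\[h=|\psi|,\qquad u=\psi/h,\qquad W=u^\perp,\qquad \nu_x=\nu^1_{x_1}\times\dots\times\nu^k_{x_k},\qquad\nu=\nu_o.\]
We prove Theorem \ref{orbit} with this value of $h$, which shows that it is the entropy. The vector $u$ is interior to $V^+$, and it is fixed by $\iota$ and by $H$. For $\g\in\G$, write
\[\kappa_\g=\kappa(o,\g o),\qquad a(\g)=\ip u{\kappa_\g}\ge0,\qquad w(\g)=|\kappa_\g-a(\g)u|,\qquad\hat\g=(\g^{-1}o,\g o).\]
Then $d(o,\g o)^2=a(\g)^2+w(\g)^2$. By Lemma \ref{densities}(2) and properness,
\begin{equation}\label{crude}
\#\{\g\in\G:|\kappa_\g-v|\le1\}\le C_\eps e^{h\ip uv+\eps|v|}.
\end{equation}

\section{Gromov Products}

Identify $\eta\in F$ with the endpoint of a ray in $Y$ that is constant in $E$ and moves in $X_i$ with speed $|u_i|$ toward $\eta_i$. In types (S) and (B) this means toward the point $\eta_i(u_i/|u_i|)$. Then $F$ is a compact $\G$-invariant subset of $\bd Y$. A sequence $y_n\in Y$ going to infinity accumulates only in $F$ exactly when $\kappa(o,y_n)/d(o,y_n)\to u$.

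For $(\xi,\eta)\in\Ft$, the union of the lines from $\xi$ to $\eta$ in $Y$ is
\begin{equation}\label{parallel}
P(\xi,\eta)=E\times\prod_iP(\xi_i,\eta_i)\cong V\times K,
\end{equation}
where $K$ is compact and convex. We take $\sigma_\eta(o,\cdot)$ as the coordinate in $V$. Moving by $v\in V^+$ in this coordinate is a displacement of vector distance $v$.

For $x,y\in Y$ put $G(x,y)=\kappa(x,o)+\kappa(o,y)-\kappa(x,y)$. Its component in $E$ is zero.

\begin{lemma}\label{limits}
If $z_n\in Y$ tends to $\eta\in F$, then $\kappa(x,z_n)-\kappa(y,z_n)\to\sigma_\eta(x,y)$. The function $G$ extends continuously to $(Y\times Y)\cup(Y\times F)\cup\Ft$, with
\[G(x,\eta)=\kappa(x,o)-\sigma_\eta(x,o),\qquad G(\xi,\eta)=\iota\sigma_\xi(o,z)+\sigma_\eta(o,z)\]
for every $z\in P(\xi,\eta)$.
\end{lemma}

\begin{proof}
We may work in one factor $X_i$. In type (R), the first claim is the definition of $b_\eta$. In types (S) and (B), let $v\in V_i^+$ be a unit vector and $\zeta$ any chamber. Concavity, the first variation formula, and (i) give
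\[\ip v{\sigma_\zeta(x,z)}\le d(x,z)\cos\angle_x(z,\zeta(v))\le\ip v{\kappa(x,z)}.\]
Extend $[x,z_n]$ and $[y,z_n]$ to rays ending in chambers $\eta_n$ and $\eta_n'$. By (iii),
\[\ip v{\sigma_{\eta_n'}(x,y)}\le\ip v{\kappa(x,z_n)-\kappa(y,z_n)}\le\ip v{\sigma_{\eta_n}(x,y)}.\]
Both $\eta_n$ and $\eta_n'$ tend to $\eta$ by (ii). Since $V_i^+$ spans $V_i$, the first claim follows.

Now let $x_n\to\xi$ and $y_n\to\eta$, with $\xi,\eta$ opposite. We claim that, after passing to a subsequence, there are points $z_n\to z\in P(\xi,\eta)$ with
\[\kappa(x_n,y_n)=\kappa(x_n,z_n)+\kappa(z_n,y_n).\]
In type (R), Lemma \ref{ballmann}(1) provides such points on $[x_n,y_n]$.

In types (S) and (B), extend $[x_n,y_n]$ to a line. The comparison angle at $o$ between $x_n$ and $y_n$ tends to $\pi$, so the other two angles of this triangle tend to $0$. Hence the endpoints of the line tend to $\xi$ and $\eta$. By (ii) and (iv), the line is eventually regular, and the maximal flat containing it has points $z_n$ tending to a point $z\in P(\xi,\eta)$. In this flat, the vectors $z_n-x_n$ and $y_n-z_n$ make angles tending to $0$ with the line, whose type tends to an interior direction of $V_i^+$. So they lie in the same chamber, and the claim follows.

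By the first part of the lemma, $G(x_n,y_n)\to\iota\sigma_\xi(o,z)+\sigma_\eta(o,z)$. This expression is constant for $z\in P(\xi,\eta)$, so the whole sequence converges. Continuity of the extension follows by a diagonal argument.
\end{proof}

In particular, $\sigma_\eta$ is $1$-Lipschitz in each variable and $\ip u{\sigma_\eta}=b_\eta$. Thus $d\nu_x/d\nu_y=e^{-hb_\eta(x,y)}$. Put $g=\ip uG$. For $\g\in\G_0$ and $\eta\in F$, the lemma gives
\begin{equation}\label{key}
\sigma_{\g\eta}(o,\g o)=\kappa_\g-G(\g^{-1}o,\eta),\qquad
d\nu(\g\eta)=e^{-ha(\g)+hg(\g^{-1}o,\eta)}\,d\nu(\eta).
\end{equation}

\section{The Bowen--Margulis Measure}\label{measure section}

Let $\Omega=\Ft\times V$. For $\omega=(\xi,\eta,s)$ and $v\in V$, write $\omega+v=(\xi,\eta,s+v)$. The \emph{section} of $\omega$ is the subset $\{s\}\times K$ of $P(\xi,\eta)$ in \eqref{parallel}. The group $\G_0$ acts on $\Omega$, compatibly with sections, by
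\[\g(\xi,\eta,s)=\big(\g\xi,\ \g\eta,\ \sigma_{\g\eta}(o,\g o)+\rho(\g)s\big).\]
By Lemma \ref{ballmann}(1) and (iv), the sections of the points of a compact subset of $\Omega$ lie in a bounded subset of $Y$. So the action is proper. The measure
\[dm=e^{hg(\xi,\eta)}\,d\nu(\xi)\,d\nu(\eta)\,ds\]
does not depend on the base point $o$, and is therefore $\G_0$-invariant. It is also $V$-invariant. Fix a continuous $\chi_\Omega\ge0$ with $\sum_{\g\in\G_0}\chi_\Omega\circ\g=1$. We integrate $\G_0$-invariant functions against $\chi_\Omega\,dm$, and we put $\|m\|=\int\chi_\Omega\,dm$.

\begin{lemma}\label{finite}
$0<\|m\|<\infty$.
\end{lemma}

\begin{proof}
Positivity follows from Lemma \ref{densities}(3). Choose $D$ with $\G_0B(o,D)\supseteq Y$. Every orbit in $\Omega$ contains a point whose section meets $B(o,D)$. Such a point lies in $\{g\le2D,\ |s|\le D\}$, and this set has finite measure.
\end{proof}

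\begin{lemma}\label{conull}
For every $\xi\in F$, almost every point of $F$ is opposite to $\xi$.
\end{lemma}

\begin{proof}
Only a factor $X_i$ of type (R) needs an argument. By Poincar\'e recurrence, for almost every $\omega=(\xi,\eta,s)$ there are $t_n\to\infty$ and $\g_n\in\G_0$ with $\g_n^{-1}(\omega+t_nu)\to\omega$. Then $\g_no$ stays close to a line ending at $\eta$ and tends to $\eta$. Also $\g_n^{-1}\eta\to\eta$ and $\g_n^{-1}\xi\to\xi$, so $\g_n^{-1}o\to\xi$ by Lemma \ref{pi}. The numbers
\[\nu^i_o(\{\g_n^{-1}\eta_i\})=e^{\psi_ib_{\eta_i}(o,\g_no)}\,\nu^i_o(\{\eta_i\})\]
are bounded, so $\eta_i$ is not an atom.

Suppose some point other than $\eta_i$ is not opposite to $\eta_i$. Since $d_T$ is a length metric, there is $\zeta$ with $\theta=d_T(\zeta,\eta_i)\in(0,\pi)$. Let $\zeta'$ be an accumulation point of $\g_n^{-1}\zeta$. Lemma \ref{pi} gives $d_T(\zeta',\xi_i)\le\pi-\theta$, and lower semicontinuity gives $d_T(\zeta',\eta_i)\le\theta$. This contradicts $d_T(\xi_i,\eta_i)>\pi$. (This argument is adapted from \cite{ricks-mixing}.)

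By Lemma \ref{densities}(3) and Fubini's theorem, $\nu^i_o$ has no atoms and almost every point of $F_i$ is opposite to all the others.
\end{proof}

\section{Averaged Mixing}\label{mixing section}

Let $\cH$ be the real Hilbert space of $\G_0$-invariant functions in $L^2(\chi_\Omega\,dm)$. For $\varphi\in C_c(\Omega)$ put $\bar\varphi=\sum_{\g\in\G_0}\varphi\circ\g$. These functions are bounded and dense in $\cH$, and $\ip{\bar\varphi}\Phi=\int\varphi\Phi\,dm$.

Let $B_R$ be the ball of radius $R$ in $W$ and $|B_R|$ its volume. If $r=1$, then $W$ is a point of volume $1$. Define
\[T_{t,R}\Phi(\omega)=\frac1{|B_R|}\int_{B_R}\Phi(\omega+tu+v)\,dv.\]
Since $H$ fixes $u$ and preserves $B_R$, these operators act on $\cH$. They are commuting contractions, and $T_{t,R}^*=T_{-t,R}$. In this section and the next, limits are taken as
\begin{equation}\label{regime}
t\to\infty,\qquad R\to\infty,\qquad R/t\to0.
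\end{equation}

By Lemma \ref{conull}, elements of $\cH$ are defined almost everywhere on $F\times F\times V$. Let $\cH^+$ consist of those that depend only on $(\eta,\ip us)$. Let $\cH^-$ consist of those that depend only on $(\xi,\ip us-g(\xi,\eta))$. Put $\cK=\cH^+\cap\cH^-$. Every $T_{t,R}$ preserves $\cK$ and $\cK^\perp$, and acts on $\cK$ as translation by $tu$.

\begin{lemma}\label{hopf}
If $\Phi\in\cK^\perp$, then $T_{t,R}\Phi\to0$ weakly.
\end{lemma}

\begin{proof}
Let $\varphi\in C_c(\Omega)$, let $\xi$ and $\xi'$ be opposite to $\eta$, and let $v_n\to\infty$ in $V$ with $v_n/|v_n|\to u$. We first show that
\[\bar\varphi(\xi,\eta,v_n)-\bar\varphi(\xi',\eta,v_n)\to0.\]
By properness, each sum has boundedly many nonzero terms. Suppose $\g_n^{-1}$ takes one of the two points into $\supp\varphi$. Then $\g_no\to\eta$. Pass to a subsequence along which $\g_n^{-1}o$ converges. By Lemma \ref{pi}, $\g_n^{-1}\xi$ and $\g_n^{-1}\xi'$ have the same limit. The other coordinates of the two translated points are equal, so the corresponding terms differ by $o(1)$.

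Let $T$ be a weak operator limit of a sequence $T_n=T_{t_n,R_n}$ satisfying \eqref{regime}. For $v\in W$, the balls $B_{R_n}$ and $B_{R_n}+v$ differ by a vanishing fraction of their volume. Hence
\[T_n\bar\varphi(\xi,\eta,s)-T_n\bar\varphi(\xi',\eta,s+v)\to0\]
boundedly, for almost every $(\xi,\xi',\eta,s,v)$. Therefore $T\bar\varphi\in\cH^+$, and by density $T\cH\subseteq\cH^+$.

Now use the coordinate $s-G(\xi,\eta)=-\iota\sigma_\xi(o,\cdot)$ in place of $s$. The action of $\G_0$ on this coordinate does not involve $\eta$. The same argument, with $\xi$ and $\eta$ exchanged, gives $T^*\cH\subseteq\cH^-$.

The operator $T$ commutes with every $T_n^*$, and hence with $T^*$. So $T$ is normal, and the ranges of $T$ and $T^*$ have the same closure. Thus $T\cH\subseteq\cK$. Since $T$ preserves $\cK^\perp$, it vanishes there. Weak compactness of the set of contractions finishes the proof.
\end{proof}

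\begin{lemma}\label{phase}
There are a nonzero closed subgroup $\Lambda\le\R$ and measurable maps $\alpha^\pm\colon F\to\R/\Lambda$ with the following properties.
\begin{enumerate}
\item $g(\xi,\eta)\equiv\alpha^-(\xi)+\alpha^+(\eta)$ almost everywhere.
\item The map $\vartheta(\xi,\eta,s)=\ip us-\alpha^+(\eta)\in\R/\Lambda$ is $\G_0$-invariant almost everywhere, and $\cK$ consists of the square integrable functions of $\vartheta$.
\item If $\g\in\G_0$ fixes $\eta\in F$, then $b_\eta(o,\g o)\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard a dense sequence in $\cK$ as one map $\Phi\colon\Omega\to\R^{\mathbb N}$. With $\tau=\ip us$, we have
\[\Phi=\Phi^+(\eta,\tau)=\Phi^-(\xi,\tau-g(\xi,\eta))\]
almost everywhere. Fix a typical $\xi_0$ and put $f=\Phi^-(\xi_0,\cdot)$. Let $\Lambda$ be the closed group of translations that preserve $f$ almost everywhere, and put $\alpha^+=g(\xi_0,\cdot)$ modulo $\Lambda$.

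Then $\Phi=f\circ\vartheta$, and $\Phi^-(\xi,\cdot)=f(\cdot+g(\xi,\eta)-\alpha^+(\eta))$ for almost every $(\xi,\eta)$. The left side does not involve $\eta$, which proves (1). Invariance of $\Phi$ gives
\[b_{\g\eta}(o,\g o)\equiv\alpha^+(\g\eta)-\alpha^+(\eta)\]
for almost every $\eta$, so $\vartheta$ is invariant. By (1), square integrable functions of $\vartheta$ lie in $\cK$. They exhaust $\cK$ because $\Phi=f\circ\vartheta$. The image of $\chi_\Omega\,dm$ under $\vartheta$ is a finite, nonzero, translation invariant measure on $\R/\Lambda$. Hence $\Lambda\ne0$.

For almost every $\xi$, the number $b_{\g\eta}(o,\g o)-g(\xi,\g\eta)+g(\xi,\eta)$ lies in $\Lambda$ for almost every $\eta$. By continuity and full support, it does so wherever it is defined. Taking $\xi$ opposite to a fixed point of $\g$ gives (3).
\end{proof}

\begin{definition}
If $\Lambda=\R$, the \emph{period} is $p=0$, and $dl$ denotes Lebesgue measure on $\Lambda$. Otherwise the period is the positive generator $p$ of $\Lambda$, and $dl$ denotes $p$ times counting measure. For $f\in C_c(\overline Y\times\overline Y\times\R)$, put
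\[L_t(f)=\frac1{\|m\|}\int_{F\times F}\int_\Lambda f\big(\xi,\eta,\,l+g(\xi,\eta)-t\big)\,dl\,d\nu(\xi)\,d\nu(\eta).\]
\end{definition}

We now choose test functions. Let $f_1,f_2\in C(\overline Y)$ and $\beta_1,\beta_2\in C_c(\R)$ be nonnegative. There are nonnegative $A_1,A_2\in C_c(\Ft)$ such that, on $F$,
\begin{equation}\label{marginals}
\int A_1(\xi,\eta)e^{hg(\xi,\eta)}\,d\nu(\xi)=f_1(\eta),\qquad
\int A_2(\xi,\eta)e^{hg(\xi,\eta)}\,d\nu(\eta)=f_2(\xi).
\end{equation}
Indeed, by compactness and Lemma \ref{densities}(3) we can first make these integrals positive everywhere, and then multiply by a function of one variable. Fix a nonnegative radial $\theta\in C_c(W)$ of integral $1$, write $s^\perp$ for the component of $s$ in $W$, and put
\begin{align*}
\varphi_1(\xi,\eta,s)&=A_1(\xi,\eta)\,\beta_1(\ip us)\,\theta(s^\perp),\\
\varphi_2(\xi,\eta,s)&=A_2(\xi,\eta)\,\beta_2\big(\ip us-g(\xi,\eta)\big)\,\theta(s^\perp).
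\end{align*}
Finally, put
\begin{equation}\label{special}
f(\xi,\eta,\tau)=f_2(\xi)f_1(\eta)\beta(\tau),\qquad\beta(\tau)=\int\beta_1(\tau_1)\beta_2(\tau_1-\tau)\,d\tau_1.
\end{equation}

\begin{lemma}\label{correlation}
$\ip{\bar\varphi_1}{T_{t,R}\bar\varphi_2}=L_t(f)+o(1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{hopf}, we may replace $\bar\varphi_1,\bar\varphi_2$ by their projections to $\cK$. If $p=0$, these are constants, and we obtain $m(\varphi_1)m(\varphi_2)/\|m\|=L_t(f)$.

If $p>0$, the projection of $\bar\varphi_j$ is $(p/\|m\|)D_j\circ\vartheta$, where $D_j$ is the density of $\vartheta_*(\varphi_jm)$ on $\R/p\Z$. By Lemma \ref{phase}(1),
\begin{align*}
D_1(x)&=\int f_1(\eta)\sum_{\tau_1\equiv x+\alpha^+(\eta)}\beta_1(\tau_1)\,d\nu(\eta),\\
D_2(x)&=\int f_2(\xi)\sum_{\tau_2\equiv x-\alpha^-(\xi)}\beta_2(\tau_2)\,d\nu(\xi).
\end{align*}
The inner product is $(p/\|m\|)\int_0^pD_1(x)D_2(x+t)\,dx$. In this integral $\tau_1$ ranges over $\R$, and $\tau_1-\tau_2$ ranges over the coset $g(\xi,\eta)-t+p\Z$. So it equals $L_t(f)$.
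\end{proof}

\section{Counting in Slabs}

For $f\in C_c(\overline Y\times\overline Y\times\R)$, put
\[S_{t,R}(f)=\frac1{|B_R|}\sum_{\g\in\G_0,\ w(\g)\le R}e^{-ha(\g)}f\big(\hat\g,\,a(\g)-t\big).\]

\begin{proposition}\label{slabs}
In the regime \eqref{regime}, $S_{t,R}(f)=L_t(f)+o(1)$.
\end{proposition}

\begin{proof}
First let $f$ be as in \eqref{special}. We have $\ip{\bar\varphi_1}{T_{t,R}\bar\varphi_2}=|B_R|^{-1}\sum_{\g\in\G_0}I_\g$, where
\[I_\g=\int_\Omega\int_{B_R}\varphi_1(\omega)\,\varphi_2\big(\g^{-1}(\omega+tu+v)\big)\,dv\,dm(\omega)\ge0.\]
Suppose the integrand is nonzero at $\omega=(\xi,\eta,s)$ and $v$. Then the sections of $\omega$ and $\omega+tu+v$ lie at bounded distance from $o$ and $\g o$, respectively. Eventually $tu+v\in V^+$, so
\begin{equation}\label{near}
\kappa_\g=tu+v+O(1),\qquad\sigma_\eta(o,\g o)=tu+v+O(1).
\end{equation}
Thus, for a large constant $C$ with $\supp\beta\subseteq[-C,C]$, we have $I_\g=0$ unless $|a(\g)-t|\le C$ and $w(\g)\le R+C$. We claim that, uniformly over the $\g$ satisfying these two bounds,
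\begin{equation}\label{term}
e^{ha(\g)}I_\g\le f(\hat\g,a(\g)-t)+o(1),
\end{equation}
with equality if $w(\g)\le R-C$.

Substitute $\g\eta$ for $\eta$ in $I_\g$, use \eqref{key}, and integrate in $s$ and $v$. We find that $e^{ha(\g)}I_\g$ is the integral against $d\nu(\xi)\,d\nu(\eta)$ of
\begin{multline*}
A_1(\xi,\g\eta)\,e^{hg(\xi,\g\eta)}\,A_2(\g^{-1}\xi,\eta)\,e^{hg(\g^{-1}o,\eta)}\\
\times\beta\big(a(\g)-t+g(\g^{-1}\xi,\eta)-g(\g^{-1}o,\eta)\big)\,Q(\eta),
\end{multline*}
where
\[Q(\eta)=\int_W\int_{B_R}\theta(v')\,\theta\big(v'+v-\kappa_\g^\perp+G(\g^{-1}o,\eta)^\perp\big)\,dv\,dv'\in[0,1].\]
By \eqref{key} and \eqref{near}, $G(\g^{-1}o,\eta)$ is bounded wherever the integrand is nonzero. So the integrand is uniformly bounded.

It suffices to prove the claim along sequences for which $a(\g)-t\to\tau$ and $\hat\g\to(\xi_0,\eta_0)$. Since $\kappa_\g/|\kappa_\g|\to u$, both $\xi_0$ and $\eta_0$ lie in $F$. By Lemma \ref{conull}, almost every $\xi$ is opposite to $\eta_0$ and almost every $\eta$ is opposite to $\xi_0$. For these, Lemmas \ref{pi} and \ref{limits} give
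\[\g\eta\to\eta_0,\qquad\g^{-1}\xi\to\xi_0,\qquad G(\g^{-1}o,\eta)\to G(\xi_0,\eta).\]
Thus the integrand, without the factor $Q$, tends to
\[A_1(\xi,\eta_0)\,e^{hg(\xi,\eta_0)}\,A_2(\xi_0,\eta)\,e^{hg(\xi_0,\eta)}\,\beta(\tau).\]
Since $G$ is bounded on $\supp A_2$, we may take $C$ so large that eventually $Q(\eta)=1$ whenever $A_2(\xi_0,\eta)\ne0$ and $w(\g)\le R-C$. Dominated convergence and \eqref{marginals} now prove the claim.

Apply the claim with $f_1=f_2=1$, with $\beta\ge1$ on a given compact interval, and with $R+C$ in place of $R$. The correlations are bounded and $|B_{R\pm C}|/|B_R|\to1$. So the measures $S_{t,R}$ are eventually uniformly bounded on each compact set. Hence the errors in \eqref{term} contribute $o(1)$ in total, and
\[S_{t,R-C}(f)-o(1)\le\ip{\bar\varphi_1}{T_{t,R}\bar\varphi_2}\le S_{t,R+C}(f)+o(1).\]
Replacing $R$ by $R\pm C$ and using Lemma \ref{correlation} proves the proposition for the functions \eqref{special}.

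Every $f\in C_c(\overline Y\times\overline Y\times\R)$ is a uniform limit of linear combinations of such functions, with supports in a fixed compact set. Since $S_{t,R}$ and $L_t$ are uniformly bounded on that set, the general case follows.
\end{proof}

\section{Counting in Balls}\label{ball section}

STANDING HYPOTHESIS: In this section and the next, either $r\ge2$ or $p=0$.

The function $\Theta$ is then uniformly continuous and lies between two positive constants. The unit ball of $W$ has volume $\pi^q/q!$, and a direct computation gives
\begin{equation}\label{gauss}
\int_\Lambda\int_We^{h(l-t)}\,\mathbf 1\big[l+\tfrac12|v|^2\le t\big]\,dv\,dl=\Big(\frac{2\pi}h\Big)^q\,\frac{\Theta(t)}h.
\end{equation}

\begin{lemma}\label{tails}
For each $D\ge0$,
\[\lim_{J\to\infty}\ \limsup_{t\to\infty}\ \frac{\#\{\g\in\G_0:d(o,\g o)\le t+D,\ a(\g)\le t-J\}}{M(t)}=0.\]
\end{lemma}

\begin{proof}
There are $\eps\in(0,1)$ and $C$ such that
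\[\#\{\g\in\G_0:|a(\g)-t|\le1,\ w(\g)\le R\}\le Ce^{ht}R^{2q}\qquad\text{for }C\le R\le\eps t.\]
Otherwise some sequence satisfying \eqref{regime} would contradict Proposition \ref{slabs}.

If $w(\g)\ge\frac\eps2d(o,\g o)$, then $a(\g)\le\sqrt{1-\eps^2/4}\,d(o,\g o)$. By \eqref{crude}, the number of such $\g$ with $d(o,\g o)\le t+D$ is $o(e^{ht})$.

The remaining $\g$ satisfy $w(\g)\le\eps a(\g)$. Those with $t-j-1\le a(\g)\le t-j$ also satisfy $w(\g)^2\le2(t+D)(j+D+1)$. Apart from a fixed finite set of elements, there are therefore $O(e^{h(t-j)}t^qj^q)$ of them for each $j\ge1$. Sum over $j\ge J$.
\end{proof}

\begin{proposition}\label{balls}
Let $f,\delta$ be continuous real functions on $\overline Y\times\overline Y$. Then
\[\frac1{M(t)}\sum_{\substack{\g\in\G_0\\ d(o,\g o)+\delta(\hat\g)\le t}}f(\hat\g)=\frac1{\|m\|}\int_{F\times F}f\,e^{-h\delta}\,\Theta(t-g-\delta)\,d\nu\,d\nu+o(1).\]
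This remains true if $f(\hat\g)$ and $\delta(\hat\g)$ are changed by bounded errors that tend to $0$ as $\hat\g$ approaches $F\times F$.
\end{proposition}

\begin{proof}
It suffices to argue along a sequence $t\to\infty$ that converges modulo $\Lambda$, say to the class of $t_0$. Let $\mu_t$ be the measure on $\overline Y\times\overline Y\times\R\times[0,\infty)$ that gives mass $t^{-q}e^{-ha(\g)}$ to the point
\[(\hat\g,\tau,\tau')=\big(\hat\g,\ a(\g)-t,\ w(\g)^2/2t\big)\]
for each $\g\in\G_0$. Apply Proposition \ref{slabs} with $R=\sqrt{2t\tau'}$, for each fixed $\tau'>0$. It shows that $\mu_t$ converges vaguely to the image $\mu_\infty$ of $\|m\|^{-1}d\nu\,d\nu\,dl\,dv$ under
\[(\xi,\eta,l,v)\mapsto\big(\xi,\ \eta,\ l+g(\xi,\eta)-t_0,\ \tfrac12|v|^2\big).\]

For $(\tau,\tau')$ in a compact set we have $d(o,\g o)=t+\tau+\tau'+o(1)$. The set $\{\tau+\tau'+\delta=0\}$ is $\mu_\infty$-null, because either $l$ or $|v|^2$ has a nonatomic distribution. Among the elements in our sum, a lower bound on $\tau$ confines $(\tau,\tau')$ to a compact set, and Lemma \ref{tails} controls the rest. Therefore the sum, divided by $t^qe^{ht}$, tends to
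\[\int f\,e^{h\tau}\,\mathbf 1[\tau+\tau'+\delta\le0]\,d\mu_\infty.\]
Now apply \eqref{gauss} with $t_0-g-\delta$ in place of $t$.

For fixed $D$, the formula shows that only $o(M(t))$ elements with $d(o,\g o)\le t+D$ have $\hat\g$ outside a given neighborhood of $F\times F$. Together with the uniform continuity of $\Theta$, this gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbit}]
Let $x,y\in X$. If $\hat\g\to(\xi,\eta)\in F\times F$, then
\[d(x,\g y)-d(o,\g o)\to\delta(\xi,\eta):=b_\eta(x,o)+b_\xi(y,o).\]
Extend $\delta$ continuously, and apply Proposition \ref{balls} with $f=1$. This gives the asymptotic formula for $\G_0$, with coefficient
\[\frac1{\|m\|}\int_{F\times F}e^{-hb_\eta(x,o)}\,e^{-hb_\xi(y,o)}\,\Theta(t-g-\delta)\,d\nu(\xi)\,d\nu(\eta).\]
For $\G$, add the formulas for the pairs $(x,\g_jy)$, where the $\g_j$ represent the cosets of $\G_0$. If $p=0$, the resulting coefficient is a function of $x$ times a function of $y$. It is symmetric because $N_t$ is, so it has the form $c(x)c(y)$.

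Finally, choose a nonnegative $\chi\in C_c(X)$ with $\sum_{\g\in\G}\chi\circ\g=1$. Then $\mu(B(x,t))=\int\chi(y)N_t(x,y)\,d\mu(y)$, and dominated convergence applies.
\end{proof}

\section{Counting Periodic Flats}

\subsection{Regular elements}
Call a line in $Y$ \emph{regular} if it projects to a rank one line in each factor of type (R), and to a regular line in each factor of type (S) or (B). It then determines a pair $(\xi,\eta)\in\Ft$, and its parallel set in $Y$ is $P(\xi,\eta)$. Suppose the endpoints of a sequence of lines converge to a pair in $\Ft$. By Lemma \ref{ballmann}(1) and (ii), the lines are eventually regular, and the pairs they determine converge to the same limit.

Call $\g\in\G$ \emph{regular} if $\rho(\g)=1$ and $\g$ has a regular axis in $Y$. Write $(\g^-,\g^+)\in\Ft$ for the pair determined by this axis. On $P(\g^-,\g^+)=V\times K$, the element $\g$ translates the factor $V$ by
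\begin{equation}\label{jordan}
\lambda(\g)=\sigma_{\g^+}(o,\g o)=\kappa_\g-G(\g^{-1}o,\g^+),
\end{equation}
and $\ell(\g)=|\lambda(\g)|$. Let $\Pi_\g$ be the copy of $V$ over the circumcenter of $K$. This flat lies in $\Min(\g)$, and it is invariant under $Z(\g)$. So $Z(\g)$ acts geometrically on $\Pi_\g$ and is virtually $\Z^r$.

\begin{lemma}\label{closing}
Suppose $\rho(\g_n)=1$ and $\hat\g_n\to(\xi,\eta)\in\Ft$. Then $\g_n$ is regular for large $n$, $(\g_n^-,\g_n^+)\to(\xi,\eta)$, and
\[\ell(\g_n)=d(o,\g_no)-g(\xi,\eta)+o(1).\]
\end{lemma}

\begin{proof}
Let $U$ be a compact neighborhood of $\eta$ in $F$ whose points are opposite to $\xi$. By Lemma \ref{pi}, $\g_nU\subseteq U$ for large $n$. By \eqref{key} and Lemma \ref{limits}, $b_{\g_n\zeta}(o,\g_no)\ge a(\g_n)-C$ for all $\zeta\in U$, with $C$ independent of $n$. The cocycle identity gives
\[d(o,\g_n^jo)\ge b_{\g_n^j\eta}(o,\g_n^jo)=\sum_{i=1}^jb_{\g_n^i\eta}(o,\g_no)\ge j\big(a(\g_n)-C\big).\]
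Hence $\ell(\g_n)\ge a(\g_n)-C$, and so $\ell(\g_n)/d(o,\g_no)\to1$.

Let $\zeta_n$ be the forward endpoint of an axis of $\g_n$. Then $b_{\zeta_n}(o,\g_no)=\ell(\g_n)$. By concavity, every $z\in[o,\g_no]$ satisfies
\[b_{\zeta_n}(o,z)\ge d(o,z)\,\ell(\g_n)/d(o,\g_no).\]
So for any accumulation point $\zeta$ of $\zeta_n$, the function $b_\zeta(o,\cdot)$ grows with unit speed along the ray from $o$ to $\eta$. This forces $\zeta=\eta$. Applying the same argument to $\g_n^{-1}$, we see that the backward endpoints tend to $\xi$. The first two claims follow. The last follows from \eqref{jordan}, because $\kappa_{\g_n}/|\kappa_{\g_n}|\to u$.
\end{proof}

\begin{theorem}\label{equidistribution}
Let $\varphi\in C_c(\Omega)$ be nonnegative. If $H$ is finite, then
\[\lim_{t\to\infty}\frac1{\Theta(t)M(t)}\sum_{\substack{\g\ \mathrm{regular}\\ \ell(\g)\le t}}\int_V\varphi(\g^-,\g^+,s)\,ds=\frac{m(\varphi)}{\|m\|}.\]
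If $H$ is infinite, the upper limit of the left side is at most $m(\varphi)/\|m\|$.
\end{theorem}

\begin{proof}
Put $f_0(\xi,\eta)=\int\varphi(\xi,\eta,s)\,ds$, so that $f_0\in C_c(\Ft)$. Extend it by zero to $F\times F$, and then to a continuous $f\ge0$ on $\overline Y\times\overline Y$. Let $\delta$ be a continuous extension of the restriction of $-g$ to $\supp f_0$. Put $f_\g=f_0(\g^-,\g^+)$ if $\g$ is regular, and $f_\g=0$ otherwise.

If $f_\g\ne0$, then $\Pi_\g$ contains an axis of $\g$ at bounded distance from $o$. Hence $d(o,\g o)-\ell(\g)$ is bounded for such elements. Moreover, if $\hat\g\to(\xi,\eta)\in F\times F$ along a sequence of them, then the endpoints of these axes tend to $(\xi,\eta)$. So $(\g^-,\g^+)\to(\xi,\eta)$, and this pair lies in $\supp f_0$.

Combining this with Lemma \ref{closing}, we obtain the following as $\hat\g$ approaches $F\times F$:
\begin{align*}
f_\g&=f(\hat\g)+o(1)&&\text{if }\rho(\g)=1,\\
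\ell(\g)&=d(o,\g o)+\delta(\hat\g)+o(1)&&\text{if }f_\g\ne0.
\end{align*}
If $H$ is finite, then $\G_0=\ker\rho$. By Proposition \ref{balls}, the sum divided by $M(t)$ is
\[\frac{\Theta(t)}{\|m\|}\int f_0\,e^{hg}\,d\nu\,d\nu+o(1)=\Theta(t)\,\frac{m(\varphi)}{\|m\|}+o(1).\]
If $H$ is infinite, the elements of $\G_0\smallsetminus\ker\rho$ are missing from the sum, and we get the upper bound.
\end{proof}

\subsection{Total volume}
The flats counted by $\Psi_t$ need not be regular, and $\G_0\backslash\Omega$ need not be compact. We show that neither fact affects the leading term.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal T$ be the set of $\g\in\G$ with $\ell(\g)>0$ and $\vol(\g)>0$. For $\g\in\mathcal T$, the flat torus theorem \cite[Corollary II.7.2]{bh} gives a $Z(\g)$-invariant $r$-flat $\Pi_\g\subseteq Y\cap\Min(\g)$. The element $\g$ acts on it by a translation. Choose these flats equivariantly under conjugation, keeping our earlier choice for regular $\g$.

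Fix a nonnegative $\chi\in C_c(Y)$ with $\sum_{\g\in\G_0}\chi\circ\g=1$, supported in a ball $B(o,D)$. Unfolding each conjugacy class gives
\begin{equation}\label{unfold}
[\G:\G_0]\,\Psi_t=\sum_{\g\in\mathcal T,\ \ell(\g)\le t}\ \int_{\Pi_\g}\chi.
\end{equation}

Let $\eps>0$, and let the $\g_j$ represent the cosets of $\G_0$. By Lemma \ref{conull}, there is a compact $\cC\subseteq\Ft$ whose complement has measure less than $\eps$ for each of the measures $(\g_j^{-1})_*\nu\times\nu$. Let $\cC'$ be a compact neighborhood of $\cC$ in $\Ft$. Choose a nonnegative $\varphi\in C_c(\Omega)$ such that
\[\bar\varphi\le1,\qquad\bar\varphi=1\text{ on }\cC'\times\{|s|\le D\},\qquad m(\varphi)\ge(1-\eps)\|m\|.\]
For example, take $\varphi=\varphi_0/\max(1,\bar\varphi_0)$, where $\varphi_0=1$ on a large compact set.

For regular $\g$, identify $\Pi_\g$ with $\{(\g^-,\g^+)\}\times V\subseteq\Omega$. Since the $\G_0$-translates of $\chi$ sum to $1$,
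\begin{equation}\label{mainterm}
\sum_{\substack{\g\text{ regular}\\ \ell(\g)\le t}}\int_{\Pi_\g}\chi\,\bar\varphi=\sum_{\substack{\g\text{ regular}\\ \ell(\g)\le t}}\int_V\varphi(\g^-,\g^+,s)\,ds.
\end{equation}
Subtract the left side of \eqref{mainterm} from the right side of \eqref{unfold}, term by term. Each difference lies between $0$ and the volume of a Euclidean $r$-ball of radius $D$. It vanishes unless $\Pi_\g$ meets $B(o,D)$, and in that case $d(o,\g o)\le t+2D$.

We claim that the difference also vanishes if $\hat\g$ is close enough to $\cC$. We may assume that $\Pi_\g$ contains an axis of $\g$ passing through $B(o,D)$. The pair of its endpoints is then close to $\cC$. So the axis is regular, and it determines a pair in $\cC'$. The $r$-flat $\Pi_\g$ lies in the parallel set $V\times K$ of this axis, so it is a slice $V\times\{\mathrm{point}\}$. Since $\g$ translates this slice, $\rho(\g)$ fixes $V^+$ pointwise. Thus $\g$ is regular. Finally, $\bar\varphi=1$ on $\Pi_\g\cap B(o,D)$, which proves the claim.

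Write $\g=\g'\g_j$ with $\g'\in\G_0$. Then $\g^{-1}o=\g_j^{-1}\g'^{-1}o$, and $\g o$ is at bounded distance from $\g'o$. By Proposition \ref{balls} and the choice of $\cC$, at most $(C\eps+o(1))M(t)$ differences are nonzero, where $C$ does not depend on $\eps$. Apply Theorem \ref{equidistribution} to \eqref{mainterm} and let $\eps\to0$. If $H$ is finite, then $[\G:\G_0]=|H|$ and the theorem is proved.

If $H$ is infinite, we obtain
\[\limsup_{t\to\infty}\frac{\Psi_t}{M(t)}\le\frac{\sup\Theta}{[\G:\G_0]},\]
and the upper limit is $0$ if there is no regular element. Suppose there is one, say $\g$. The group $H$ is finitely generated and linear, hence residually finite by Malcev's theorem. So we may choose $H_0$ of arbitrarily large index. The period may depend on this choice, but $\g$ lies in every $\G_0$, and Lemma \ref{phase}(3) gives $p\le\ip u{\lambda(\g)}$. Hence $\sup\Theta$ is bounded independently of the choice, and $\Psi_t=o(M(t))$.
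\end{proof}

\section{The Period}\label{period section}

If $r=1$, then $F=\bd X$, and Lemma \ref{phase}(3) shows that every translation length lies in $\Lambda$. In any rank we have the following restriction.

\begin{proposition}\label{period}
If $p>0$, then no factor has type (S), and every factor of type (R) has totally disconnected boundary.
\end{proposition}

\begin{proof}
By Lemma \ref{phase}(1), the cross-ratio
\[g(\xi,\eta)+g(\xi',\eta')-g(\xi,\eta')-g(\xi',\eta)\]
lies in $p\Z$ almost everywhere, hence wherever it is defined. It does not depend on the base point. Varying only the $i$-th coordinates, we see that the cross-ratios of $\ip{u_i}G$ in $X_i$ lie in $p\Z$.

Suppose $X_i$ has type (S), and let $\alpha$ be a simple root. The parallel set of a singular flat of type $\ker\alpha$ is the product of this flat with a rank one symmetric space $X'$. Fix two opposite panels at infinity of the flat, one of them the $\alpha$-face of a chamber. The chambers containing either panel are parametrized by $\bd X'$. On these chambers, with base point in $X'$, the function $\ip{u_i}G$ is $\ip{u_i}{\alpha/|\alpha|}>0$ times the corresponding function $G$ of $X'$. The cross-ratios of $X'$ fill $\R$, a contradiction.

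Suppose $X_i$ has type (R). Let $\mathcal A$ be the infinite invariant set of endpoints of rank one axes of $\G_0$ in $X_i$. For distinct $\xi,\xi'\in\mathcal A$, consider the function $G(\xi,\cdot)-G(\xi',\cdot)$. It extends continuously to a map $\bd X_i\to[-\infty,\infty]$, which is infinite exactly at $\xi$ and $\xi'$. It takes only countably many values, so it is constant on components. In particular, a component with more than one point misses $\mathcal A$.

Let $\eta,\eta'$ lie in such a component, and write $G_x$ for the function $G$ with base point $x$. Then
\[\Delta(x)=G_x(\xi,\eta)-G_x(\xi,\eta')\]
does not depend on $\xi\in\mathcal A$, and $\Delta(x)-\Delta(o)=b_\eta(x,o)-b_{\eta'}(x,o)$. Fix three points of $\mathcal A$. Given $x$, choose $\g\in\G_0$ with $\g^{-1}x$ in a fixed compact set. One of the three points, say $\xi$, stays a definite distance from both $\g^{-1}\eta$ and $\g^{-1}\eta'$, in a fixed metric for the cone topology. Computing $\Delta(x)$ with $\g\xi$ shows that $\Delta$ is bounded. So the Busemann functions of $\eta$ and $\eta'$ differ by a bounded amount, and $\eta=\eta'$.
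\end{proof}

\section{Recognizing Standard Actions}

\begin{proof}[Proof of Proposition \ref{examples}]
We first find an invariant closed convex product $E\times\prod X_i$ in which every $X_i$ either has type (S) or (B) or admits some isometry with a rank one axis.

In case (1), take $X$ itself. In case (2), take the de Rham decomposition. The isometry groups of the factors satisfy the duality condition, so the rank rigidity theorem for manifolds and the density of rank one axes apply \cite[Chapters III and IV]{ballmann}. In case (3), take the irreducible factors of the essential core, and apply \cite[Theorems A and 6.3]{caprace-sageev}. Those theorems allow cocompact groups that are not discrete.

In case (4), take the canonical product decomposition \cite{caprace-monod}. By \cite[Theorem A]{cls}, a proper, geodesically complete $\CAT(0)$ space with a geometric action has a periodic rank one line, or is a nontrivial product, a symmetric space of higher rank, or a Euclidean building of higher rank. An irreducible, non-flat, proper Euclidean building of higher rank with cocompact isometry group has type (B) for its thick structure; compare \cite[Section 4.9]{kl}.

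Now let $X_i$ admit a rank one axis, with an endpoint $\eta$. Suppose the stabilizer of the factor has no finite orbit in $\bd X_i$. Choose $\g_n$ in this stabilizer with $\g_no\to\eta$ and $\g_n^{-1}o\to\xi$ in $\overline{X_i}$. Multiplying on the right by a fixed element, we may assume $\xi\ne\eta$. By Lemma \ref{ballmann}, $\g_n$ eventually has a rank one axis in $X_i$. So $X_i$ has type (R).

Otherwise, a finite index subgroup of $\G$ fixes a point of $\bd X_i$. A boundary point fixed by a geometric action is an endpoint of a line whose other endpoint is also fixed \cite{adams-ballmann,caprace-monod}. The parallel set of this line in $X_i$ is invariant under the subgroup, hence coarsely dense. Its cross section is bounded, since otherwise $\bd X_i$ would have Tits diameter $\pi$. We replace $X_i$ by the line through the circumcenter of the cross section, and absorb this line into $E$. Some factor remains, because $\G$ is not virtually abelian.
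\end{proof}

\section{Nonuniform Lattices}

Definition \ref{standard} makes sense for any closed cocompact subgroup $L\le\Isom X$. The orbit count then holds for all of its lattices.

\begin{theorem}
Let $L\le\Isom X$ be closed, cocompact, and standard, and let $\G$ be a lattice in $L$. Then the formula for $N_t(x,y)$ in Theorem \ref{orbit} holds, provided $r\ge2$ or $p=0$. The period is subject to Proposition \ref{period}.
\end{theorem}

\begin{proof}
Let $L_0$ be the open subgroup of finite index that acts trivially on $V_1\oplus\dots\oplus V_k$, and put $\G_0=\G\cap L_0$. Use $L_0$ in place of $\G_0$ in the proofs of Lemma \ref{densities} and Proposition \ref{period}. Then $m$ is $L_0$-invariant. The only other use of cocompactness in the orbit count was Lemma \ref{finite}.

Let $f$ be the indicator function of $\{g\le2D,\ |s|\le D\}$. The group $L_0$ is cocompact and unimodular. So for large $D$ there is $c_0>0$ with $\int_{L_0}f(\phi\omega)\,d\phi\ge c_0$ for every $\omega\in\Omega$. Integrating against $\chi_\Omega\,dm$ and unfolding gives
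\[c_0\|m\|\le\vol(L_0/\G_0)\,m(f)<\infty.\qedhere\]
\end{proof}

\end{document}
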